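\documentclass[11pt,letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\NP}{NP}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\init}{in}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}

\title{Factoring sparse polynomials in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f(X_1,\dots,X_n)$ be a polynomial over a perfect field of characteristic $p>0$ with at most $s$ terms and degree at most $d$ in each variable. We construct a substitution of monomials in $O(p\log s\log(nd))$ variables for $X_1,\dots,X_n$ that depends only on the support of $f$ and sends distinct irreducible factors to distinct irreducible factors. Over $\F_q$, we decide irreducibility deterministically in time $s^{O(p\log d)}\poly(n,\log q)$, and we factor $f$ deterministically in time $s^{O(p\log^2(nd))}$ times a polynomial in $\log q$ and the size of the output. In every fixed positive characteristic, this derandomizes the factorization of sparse polynomials in quasi-polynomial time, with no restriction on the individual degrees. We also obtain hitting sets of quasi-polynomial size for sums of two products of sparse polynomials. The proofs rest on the fact that the logarithmic derivatives of the factors, multiplied by $f$, are supported on a self-similar set with few lattice points.
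\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Throughout, $k$ is a perfect field of characteristic $p>0$ and
\[
R_n=k[X_1^{\pm1},\dots,X_n^{\pm1}].
\]
This is a unique factorization domain whose units are the terms $cX^a$ with $c\neq0$. For $A,B\subseteq\R^n$ and an integer $t\geq1$, we write $A+B$ for the sumset, $tA$ for the sum of $t$ copies of $A$, and $t\cdot A$ for the dilate. In all estimates, the parameters $n$, $s$, $d$ are at least $2$.

The set of exponents occurring in $f\in R_n$ is $\supp(f)$, and its convex hull is the Newton polytope $\NP(f)$. For nonzero $f,g\in R_n$, we have
\begin{equation}\label{basic}
\NP(fg)=\NP(f)+\NP(g)
\qquad\text{and}\qquad
\supp(f^p)=p\cdot\supp(f).
\end{equation}

Each $w\in\Z^n$ defines a $k$-linear derivation $\delta_w$ of $R_n$, and of its field of fractions, by
\[
\delta_wX^a=\langle w,a\rangle X^a.
\]
It satisfies $\delta_w^p=\delta_w$. The operator $\Pi_w=1-\delta_w^{p-1}$ keeps the terms $X^a$ with $p\mid\langle w,a\rangle$ and deletes all others.

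We call $w$ \emph{transversal} to an irreducible element $g\in R_n$ if $g\nmid\delta_wg$. Three facts about this notion will be used repeatedly:
\begin{enumerate}[label=\alph*)]
\item If $w$ is transversal to $g$, then $\delta_wg/g$ has a simple pole along $g$ and no other pole.
\item Otherwise, $\delta_wg/g\in\F_p$. Indeed, $\supp(\delta_wg)\subseteq\supp(g)$, so the quotient is constant by \eqref{basic}. It equals $\langle w,a\rangle$ for every $a\in\supp(g)$.
\item The vectors that are not transversal to $g$ form a subgroup of $\Z^n$. This subgroup is proper, since otherwise all exponents of $g$ would be congruent modulo $p$ and $g$ would be a unit times a $p$-th power. Hence, some standard basis vector is transversal to $g$. As no group is a union of two proper subgroups, any two irreducible elements have a common transversal vector.
\end{enumerate}

For $0\neq f\in R_n$, consider the $\F_p$-vector space
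\[
N_w(f)=\{u\in R_n\mid u^p=\Pi_w(f^{p-1}u)\}.
\]
The next lemma is a form of the classical description of logarithmic derivatives in characteristic $p$ (see \cite{Jac37}). In one variable, it underlies Niederreiter's factoring algorithm \cite{Nie93}. Logarithmic derivatives are also used to factor multivariate polynomials in \cite{Gao03}.

\begin{lemma}\label{logder}
Let $g_1,\dots,g_r$ represent the irreducible factors of $f$ to which $w$ is transversal. Then,
\[
f,\quad f\,\frac{\delta_wg_1}{g_1},\quad\dots,\quad f\,\frac{\delta_wg_r}{g_r}
\]
form a basis of $N_w(f)$ over $\F_p$.
\end{lemma}
\begin{proof}
Write $\delta=\delta_w$ and $\varphi=u/f$, and let $L$ be the field of fractions of $R_n$. Dividing by $f^p$, which commutes with $\delta$, we see that $u\in N_w(f)$ if and only if
\[
\varphi^p+\delta^{p-1}(\varphi)=\varphi.
\]
Jacobson's formula $(\delta+\varphi)^p=\delta^p+\varphi^p+\delta^{p-1}(\varphi)$ shows that this is equivalent to $\nabla^p=\nabla$ for the operator $\nabla=\delta+\varphi$ on $L$.

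The condition holds for $\varphi=1$. It also holds for $\varphi=\delta g_i/g_i$, because then $\nabla=g_i^{-1}\circ\delta\circ g_i$. Thus, the listed elements lie in $N_w(f)$, and fact a) shows that they are linearly independent.

Conversely, if $\nabla^p=\nabla$, then $\prod_{c\in\F_p}(\nabla-c)=0$, so $\nabla h=ch$ for some $h\in L^\times$ and $c\in\F_p$. This says that $\varphi=c-\delta h/h$. Factoring $h$ and using b), we write $\varphi$ as an $\F_p$-linear combination of $1$ and of functions $\delta g/g$, with $g$ irreducible and $w$ transversal to $g$. Each $g$ with a nonzero coefficient is a pole of $u/f$ and therefore divides $f$.
\end{proof}

Our aim is to factor a polynomial with $s$ terms and degree at most $d$ in each variable without using randomness. Randomized algorithms that are polynomial in $n$, $s$, $d$ and the size of the output were found by von zur Gathen and Kaltofen \cite{GK85} for a bounded number of factors, and by Kaltofen \cite{Kal89} in general. (See also \cite{KT90}.) Derandomizing them is a long-standing problem. Bhargava, Saraf and Volkovich \cite{BSV20} gave a deterministic algorithm with running time $s^{\poly(d)\log n}$, apart from the dependence on the field. This is quasi-polynomial when $d$ is bounded. The recent algorithms in \cite{CS26} and \cite{BKRS26} also assume that $f$ or the factors sought have small individual degree. Without such an assumption, subexponential time is possible in characteristic zero \cite{BKRSS25}. We know of no published deterministic algorithm that is quasi-polynomial in $n$, $s$ and $d$, even for testing irreducibility over $\F_2$.

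We give such algorithms over all finite fields of fixed characteristic. They remain quasi-polynomial when $p$ is bounded by a power of $\log(nsd)$. The argument is arranged as follows.

In section~\ref{selfsimilar_section}, we attach to each finite set $F\subset\Z^n$ a self-similar set whose set of lattice points $K_F$ satisfies
\[
\supp(u)\subseteq K_F\qquad\text{whenever }\supp(f)\subseteq F\text{ and }u\in N_w(f).
\]
If $F$ consists of $s$ points of $\{0,\dots,d\}^n$, then $|K_F|\leq s^{O(p\log d)}$.

In section~\ref{substitution_section}, we use these sets to lift logarithmic derivatives along monomial substitutions. This leads to Theorem~\ref{bertini}, which gives a criterion for a substitution to preserve the factorization of every polynomial supported on $F$.

Substitutions that meet the criterion and involve few variables are constructed in section~\ref{matrix_section}. The hitting sets mentioned in the abstract appear there as Corollary~\ref{hitting}.

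Section~\ref{factoring_section} contains the irreducibility test (Theorem~\ref{irreducibility}) and the factoring algorithm (Theorem~\ref{factoring}).

\section{Self-similar sets}\label{selfsimilar_section}

Let $F\subset\Z^n$ be finite and nonempty, and let $S=(p-1)F$ be its $(p-1)$-fold sumset. Define
\[
A_F=\bigg\{\sum_{t\geq1}p^{-t}c_t\ \bigg|\ c_1,c_2,\ldots\in S\bigg\}\subset\R^n
\qquad\text{and}\qquad
K_F=A_F\cap\Z^n.
\]
Since $\sum_{t\geq1}(p-1)p^{-t}=1$, we have
\[
F\subseteq K_F\subseteq A_F\subseteq\hull(F).
\]
Put $S_t=S+p\cdot S+\dots+p^{t-1}\cdot S$. Splitting off the first $t$ summands gives
\begin{equation}\label{selfsimilar}
p^t\cdot A_F=S_t+A_F.
\end{equation}
In particular, $p\cdot K_F\subseteq S+K_F$. No larger finite set has this property:

\begin{lemma}\label{maximal}
If $U\subset\Z^n$ is finite and $p\cdot U\subseteq S+U$, then $U\subseteq K_F$.
\end{lemma}
\begin{proof}
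Starting from $b_0\in U$, choose successively $c_t\in S$ and $b_t\in U$ with $pb_{t-1}=c_t+b_t$. The points $b_t$ are bounded, so $b_0=\sum_{t\geq1}p^{-t}c_t$.
\end{proof}

\begin{corollary}\label{support}
If $f\neq0$ is supported on $F$, then every element of $N_w(f)$ is supported on $K_F$.
\end{corollary}
\begin{proof}
By \eqref{basic}, the equation $u^p=\Pi_w(f^{p-1}u)$ implies that $p\cdot\supp(u)\subseteq S+\supp(u)$.
\end{proof}

The use of a Frobenius equation to describe exponents digit by digit is familiar from Christol's theorem \cite{Chr79}. What matters here is that about $\log_pd$ digits determine a lattice point, however large the dimension is.

\begin{lemma}\label{size}
Assume that $F\subseteq\{0,\dots,d\}^n$ and $|F|\leq s$, and let $p^t>d$. Then,
\[
|K_F|\leq s^{(p-1)t},
\]
and $K_F$ can be computed in time $\poly(n,s^{pt})$.
\end{lemma}
\begin{proof}
Let $b\in K_F$. By \eqref{selfsimilar}, we have $p^tb=c+b'$ with $c\in S_t$ and $b'\in[0,d]^n$. As $d<p^t$, the point $b$ is obtained by rounding up each coordinate of $c/p^t$. The bound follows from $|S_t|\leq s^{(p-1)t}$.

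To compute $K_F$, let $U$ be the set of all these rounded points, and repeatedly remove points $b$ with $pb\notin S+U$. No point of $K_F$ is ever removed, and the final set is contained in $K_F$ by Lemma~\ref{maximal}.
\end{proof}

\begin{example}
For $F=\{0,d\}^n$, we get $A_F=[0,d]^n$. If $p=2$ and $d=2^t-1$, then $|K_F|=|F|^t$, so the bound in Lemma~\ref{size} is attained.
\end{example}

\section{Monomial substitutions}\label{substitution_section}

An integer $m\times n$ matrix $M$ defines a ring homomorphism
\[
R_n\to R_m=k[Y_1^{\pm1},\dots,Y_m^{\pm1}],\qquad
f=\sum_af_aX^a\ \mapsto\ f^M=\sum_af_aY^{Ma}.
\]
For $\lambda\in\Z^m$ and $w=M^T\lambda$, we have
\begin{equation}\label{commute}
(\delta_wf)^M=\delta_\lambda f^M
\qquad\text{and}\qquad
(\Pi_wf)^M=\Pi_\lambda f^M.
\end{equation}

We call $M$ \emph{faithful} for $F$ if the following two conditions hold:
\begin{enumerate}[label=(F\arabic*)]
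\item\label{F1} $M$ is injective on $S+K_F$.
\item\label{F2} If $\xi\in A_F$ and $M\xi\in\Z^m$, then $\xi\in\Z^n$.
\end{enumerate}
A faithful matrix stays faithful when rows are appended. The set $S+K_F$ contains translates of $F$, of $K_F$ and of $F+K_F$, so $M$ is injective on these sets as well. Since $A_{MF}=MA_F$, condition \ref{F2} implies that
\begin{equation}\label{KMF}
K_{MF}=MK_F.
\end{equation}

\begin{lemma}\label{lifting}
Let $M$ be faithful for $F$ and let $f\neq0$ be supported on $F$. Let $\lambda\in\Z^m$ and $w=M^T\lambda$. Then, $u\mapsto u^M$ is an isomorphism from $N_w(f)$ to $N_\lambda(f^M)$.
\end{lemma}
\begin{proof}
We have $f^M\neq0$ by \ref{F1}. The map is well-defined by \eqref{commute}, and it is injective by Corollary~\ref{support} and \ref{F1}.

Let $v\in N_\lambda(f^M)$. By Corollary~\ref{support} and \eqref{KMF}, it is supported on $MK_F$, so $v=u^M$ for some $u$ supported on $K_F$. The difference $u^p-\Pi_w(f^{p-1}u)$ is supported on $S+K_F$, and its image in $R_m$ is zero. By \ref{F1}, the difference itself is zero.
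\end{proof}

Let $\mathcal P_F$ be the set of irreducible elements of $R_n$ that divide some nonzero element supported on $F$. We make no assumption about the supports of the elements of $\mathcal P_F$.

\begin{theorem}\label{bertini}
Let $M$ be faithful for $F$, and let $g,g'\in\mathcal P_F$.
\begin{enumerate}[label=\alph*)]
\item $\NP(g^M)=M\NP(g)$.
\item $g^M$ is irreducible in $R_m$.
\item If $g^M$ and $(g')^M$ are associated, then so are $g$ and $g'$.
\end{enumerate}
\end{theorem}

This is a Bertini theorem for subtori. Other theorems of this kind can be found in \cite{FMZ18} for characteristic zero and in \cite{GHM+21} for positive characteristic. For our purposes, it is essential that the hypothesis can be met by an explicit matrix with few rows and small entries.

\begin{proof}
Fix $f\neq0$ supported on $F$. After multiplying by a unit, $f$ is a product $g_1^{e_1}\cdots g_r^{e_r}$ with nonassociated irreducible elements $g_i$ and exponents $e_i\geq1$.

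\emph{Step 1: Newton polytopes.}
As $M$ is injective on $F$, we have $\NP(f^M)=M\NP(f)$. By \eqref{basic},
\[
\sum_ie_i\NP(g_i^M)=\sum_ie_iM\NP(g_i).
\]
Each polytope on the left is contained in the corresponding one on the right. Comparing support functions shows that they are equal, which proves a).

The polytope $\NP(g_i)$ is not a point, so it has an edge. Any edge of a Minkowski summand of $\NP(f)$ is parallel to an edge of $\NP(f)$. The endpoints of the latter lie in $F$ and hence have different images under $M$. Therefore, $M\NP(g_i)$ is not a point, and $g_i^M$ is not a unit.

\emph{Step 2: Lifting a factor.}
Let $\pi$ be an irreducible factor of $f^M$, let $\lambda$ be any vector transversal to $\pi$, and put $w=M^T\lambda$. By Lemmas~\ref{logder} and~\ref{lifting}, there is an element $u\in N_w(f)$ with $u^M=f^M\delta_\lambda\pi/\pi$, and
\[
\frac uf=c_0+\sum_{j\in I}c_j\frac{\delta_wg_j}{g_j},
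\]
where $c_0\in\F_p$, and where $c_j\in\F_p^\times$ and $w$ is transversal to $g_j$ for all $j\in I$. Applying the substitution, we obtain
\begin{equation}\label{downstairs}
\frac{\delta_\lambda\pi}{\pi}=c_0+\sum_{j\in I}c_j\frac{\delta_\lambda g_j^M}{g_j^M}.
\end{equation}
The left-hand side has a pole along $\pi$, so there is an index $i\in I$ with $\pi\mid g_i^M$. We claim that
\begin{equation}\label{divides}
\supp(h)\subseteq F\text{ and }\pi\mid h^M\quad\Longrightarrow\quad g_i\mid h.
\end{equation}
We may assume that $h\neq0$. The same two lemmas then give an element $u'\in N_w(h)$ with $(u')^M=h^M\delta_\lambda\pi/\pi$. Now, $uh-u'f$ is supported on $F+K_F$ and has image zero, so it vanishes. Hence, $u'/h=u/f$ has a pole along $g_i$, and \eqref{divides} follows.

\emph{Step 3: Multiplicities.}
With $\pi$, $\lambda$, $w$ and $i$ as in Step 2, let $h$ be the coefficient of $\varepsilon^{e_i}$ in the power series
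\[
f\big((1+\varepsilon)^{w_1}X_1,\dots,(1+\varepsilon)^{w_n}X_n\big)\in R_n[[\varepsilon]].
\]
It is supported on $F$. The corresponding series for $g_i$ begins with $g_i+\varepsilon\delta_wg_i$. Therefore,
\[
h\equiv(\delta_wg_i)^{e_i}\cdot\frac{f}{g_i^{e_i}}\not\equiv0\pmod{g_i},
\]
and \eqref{divides} shows that $\pi\nmid h^M$.

On the other hand, $h^M$ is the coefficient of $\varepsilon^{e_i}$ in
\[
f^M\big((1+\varepsilon)^{\lambda_1}Y_1,\dots,(1+\varepsilon)^{\lambda_m}Y_m\big).
\]
If $\pi^{e}$ divides $f^M$, then this series is divisible by $\varepsilon^e$ modulo $\pi$. Thus, the multiplicity of $\pi$ in $f^M$ is at most $e_i$. Since $(g_i^M)^{e_i}$ already contributes at least $e_i$, we conclude that $\pi$ divides $g_i^M$ exactly once and divides no other $g_j^M$.

As $\pi$ was arbitrary, the product $g_1^M\cdots g_r^M$ is squarefree.

\emph{Step 4: Irreducibility.}
Suppose that some $g_i^M$ has two nonassociated irreducible factors $\pi$ and $\pi'$. Carry out Step 2 for $\pi$ with a vector $\lambda$ that is transversal to both. Only $g_i^M$ is divisible by $\pi$, so $i\in I$. Since $\pi'$ divides $g_i^M$ exactly once and divides no other $g_j^M$, the right-hand side of \eqref{downstairs} has a pole along $\pi'$. The left-hand side does not, which is a contradiction. Together with Steps 1 and 3, this proves b). Step 3 also gives c) when $g$ and $g'$ divide the same nonzero element supported on $F$.

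For the general case of c), let $g=g_i$, and let $g'$ divide a nonzero element $h$ supported on $F$. If $\pi=g^M$ is associated to $(g')^M$, then $\pi\mid h^M$. By \eqref{divides}, $g$ also divides $h$, and we are in the previous case.
\end{proof}

\begin{example}
Condition \ref{F2} cannot be dropped. The substitution $X_j\mapsto Y_j^2$ is injective on all exponents, but it makes $X_1-X_2$ reducible. Here, $A_F$ is the segment from $(1,0)$ to $(0,1)$, and \ref{F2} fails at its midpoint.
\end{example}

\section{Faithful matrices}\label{matrix_section}

From now on, $F\subseteq\{0,\dots,d\}^n$ has at most $s$ elements. Let $Q=p^E$ be the smallest power of $p$ with $Q\geq8pnd$, and let
\[
m=\lceil2(p-1)E\log_2s\rceil+2=O(p\log s\log(nd)).
\]
Note that $n$, $d$, $p$ and $Q$ are all at most $2^m$.

\begin{theorem}\label{matrices}\
\begin{enumerate}[label=\alph*)]
\item Given $F$, one can deterministically compute a faithful matrix $M\in\{0,1\}^{m\times n}$ in time $2^{O(m)}$.
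\item Given only $n$, $s$, $d$ and $p$, one can deterministically compute in time $2^{O(m\log^2Q)}$ a set $\mathcal M\subseteq\{0,1\}^{3m\times n}$ that contains a faithful matrix for every $F$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $\|x\|$ for the distance from $x\in\R$ to the nearest integer. We consider two kinds of tests for a row $\rho\in\{0,1\}^n$:
\begin{enumerate}[label=\roman*)]
\item For each nonzero difference $z$ of two points of $S+K_F$, the test
\[
\langle\rho,z\rangle\not\equiv0\pmod Q.
\]
\item For each $c\in S_E$ with $\|c_j/Q\|\geq\frac3{8p}$ for some $j$, the test
\[
\|\langle\rho,c\rangle/Q\|>\tfrac1{8p}.
\]
\end{enumerate}
Lemma~\ref{size} with $t=E-1$ gives $|S+K_F|\leq s^{(p-1)E}$, and $S_E$ obeys the same bound. Hence, there are fewer than $2^m$ tests.

We claim that $M$ is faithful if every test is passed by some row of $M$. Condition \ref{F1} follows from the tests of the first kind. Suppose that $\xi\in A_F\setminus\Z^n$ and $M\xi\in\Z^m$. By \eqref{selfsimilar}, the set $A_F$ contains a point congruent to $p\xi$ modulo $\Z^n$, and this point is also mapped into $\Z^m$. As long as $\max_j\|\xi_j\|<\frac1{2p}$, passing to this point multiplies $\max_j\|\xi_j\|$ by $p$. We can therefore assume that $\|\xi_j\|\geq\frac1{2p}$ for some $j$.

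Using \eqref{selfsimilar} again, write $Q\xi=c+\xi'$ with $c\in S_E$ and $\xi'\in[0,d]^n$. Then,
\[
\|c_j/Q\|\geq\frac1{2p}-\frac dQ\geq\frac3{8p},
\]
so $c$ defines a test. But every row $\rho$ of $M$ has $\langle\rho,\xi\rangle\in\Z$, and hence
\[
\|\langle\rho,c\rangle/Q\|\leq\frac{nd}Q\leq\frac1{8p}.
\]
No row passes this test, a contradiction. This proves the claim.

Each test is passed by at least half of all rows. In case i), the entries of $z$ have absolute value at most $pd<Q$, so some $z_j$ is nonzero modulo $Q$. In case ii), take the index $j$ from the definition. In both cases, two rows that differ only in position $j$ cannot both fail.

\begin{enumerate}[label=\alph*)]
\item List all tests. If the first few entries of $\rho$ are fixed and the others are uniformly random, the probability of passing a given test can be computed in time $\poly(n,Q)$ by tabulating the partial sums modulo $Q$. The method of conditional expectations thus finds a row that passes at least half of any given collection of tests. After $m$ rounds, no test remains.
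\item Each test is computed by a read-once branching program of width $Q$ that reads $\rho_1,\dots,\rho_n$ in order. Nisan's generator \cite{Nis92} produces, in time $2^{O(\log n\log(nQ))}$, a list of vectors in $\{0,1\}^n$ on which the acceptance probability of every such program is within $\frac14$ of its acceptance probability on $\{0,1\}^n$. For any collection of tests, some vector in the list therefore passes at least a quarter of them. Since $(3/4)^{3m}<2^{-m}$, we can let $\mathcal M$ consist of all matrices with $3m$ rows taken from the list.
\qedhere
\end{enumerate}
\end{proof}

Together with Theorem~\ref{bertini}, part b) gives one explicit list of substitutions that serves all sparse polynomials. The problem of constructing irreducibility-preserving substitutions for sparse polynomials is discussed in \cite{DST24}, where it is related to finding sparse factors.

The list also tests whether two products of sparse polynomials are equal, using only their values. For factors of bounded individual degree, this problem is treated in \cite{BV25}.

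\begin{corollary}\label{hitting}
Assume that $|k|>nd$. There is an explicit set $H\subseteq k^n$ of size $2^{O(m\log^2Q)}$ with the following property. Let $P$ and $P'$ be products of nonzero polynomials that together involve at most $s$ monomials. If $P$ and $P'$ have degree at most $d$ in each variable and agree on $H$, then $P=P'$.
\end{corollary}
\begin{proof}
Let $\mathcal M'$ consist of the matrices obtained by appending a standard basis vector as a further row to an element of $\mathcal M$. Fix a set $\Gamma\subseteq k$ of size $nd+1$. Let $H$ be the set of points $x$ with $x_j=\prod_iy_i^{M_{ij}}$, where $M\in\mathcal M'$ and $y\in\Gamma^{3m+1}$. The polynomial $(P-P')^M$ has degree at most $nd$ in each variable. If $P$ and $P'$ agree on $H$, it is therefore zero for every $M\in\mathcal M'$.

Let $F$ be the set of exponents of the monomials involved. Some $M\in\mathcal M'$ is faithful for $F$, so Theorem~\ref{bertini} shows that $P$ and $P'$ have the same irreducible factors in $R_n$, with the same multiplicities. Thus, $P=cX^zP'$ for some $c\in k^\times$ and $z\in\Z^n$. We get $cY^{Mz}=1$ for all $M\in\mathcal M'$, so $c=1$, and the appended rows show that $z=0$.
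\end{proof}

\section{Factorization over finite fields}\label{factoring_section}

In this section, $k=\F_q$, and $f\in\F_q[X_1,\dots,X_n]$ is a nonzero polynomial of degree at most $d$ in each variable, given as a list of at most $s$ terms. Let $F=\supp(f)$ and write
\[
f=cX^ag_1^{e_1}\cdots g_r^{e_r},
\]
where $g_1,\dots,g_r$ are nonassociated irreducible polynomials, none of which is a multiple of a variable. They are also the irreducible factors of $f$ in $R_n$. The exponent $a$ can be read off from $F$.

Counting the factors needs only linear algebra on $K_F$.

\begin{theorem}\label{irreducibility}
One can deterministically compute $r$, and decide whether $f$ is irreducible, in time $s^{O(p\log d)}\poly(n,\log q)$.
\end{theorem}
\begin{proof}
In this proof, an index $j\in\{1,\dots,n\}$ also stands for the $j$-th standard basis vector. Let $V$ be the $\F_p$-vector space of tuples $(u_1,\dots,u_n)$ such that
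\[
u_j\in N_j(f)\qquad\text{and}\qquad\delta_l(u_j/f)=\delta_j(u_l/f)\qquad\text{for all }j,l.
\]
After clearing denominators, these are $\F_p$-linear equations. By Corollary~\ref{support}, the unknowns can be taken to be the coefficients of the $u_j$ at the points of $K_F$. Lemma~\ref{size} shows that $\dim V$ can be computed in the stated time.

By Lemma~\ref{logder}, the first condition means that
\[
\frac{u_j}f=c_{0j}+\sum_ic_{ij}\frac{\delta_jg_i}{g_i}
\]
with unique coefficients in $\F_p$, where the sum runs over those $i$ for which $j$ is transversal to $g_i$. The function
\[
\delta_l\bigg(\frac{\delta_jg_i}{g_i}\bigg)=\frac{\delta_l\delta_jg_i}{g_i}-\frac{\delta_lg_i\cdot\delta_jg_i}{g_i^2}
\]
is symmetric in $j$ and $l$. If both are transversal to $g_i$, it has a double pole along $g_i$ and no other pole. Otherwise, it is zero. The second condition thus says that $c_{ij}=c_{il}$ whenever both are defined. Each $g_i$ has at least one transversal index, so $\dim V=n+r$.

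If a variable divides $f$, then $f$ is irreducible only if it is a scalar multiple of that variable. Otherwise, $f$ is irreducible if and only if $r=1$ and some $h=\delta_jf$ is nonzero and relatively prime to $f$ in $R_n$. To test the latter, we count the distinct irreducible factors of $f$, $h$ and $fh$ in $R_n$ and check whether the first two numbers add up to the third. These polynomials have at most $s^2$ terms and degree at most $2d$ in each variable.
\end{proof}

To find the factors, we use Lenstra's algorithm for dense polynomials \cite{Len85}. It deterministically factors a polynomial over $\F_q$ of degree at most $D$ in each of $N$ variables in time $(D+1)^{O(N)}\poly(p,\log q)$.

\begin{theorem}\label{factoring}
For a suitable scaling of $g_1,\dots,g_r$, the following can be computed deterministically, where $B=s^{O(p\log^2(nd))}$:
\begin{enumerate}[label=\alph*)]
\item The number $r$, the multiplicities $e_i$ and the degree of each $g_i$ in each variable, in time $B\poly(\log q)$.
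\item The value of $g_i$ at a given point with coordinates in a finite extension $\F_{q'}$ of $\F_q$, in time $B\poly(\log q')$.
\item The list of terms of $g_i$, in time $B\poly(\log q,|\supp(g_i)|)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Compute $K_F$ and a faithful matrix $M\in\{0,1\}^{m\times n}$ as in Theorem~\ref{matrices}. All polynomials that we factor below have at most $m+1$ variables and degree at most $nd$ in each of them. As $(nd)^{O(m)}=s^{O(p\log^2(nd))}$, Lenstra's algorithm and dense arithmetic take time within the stated bounds.

\begin{enumerate}[label=\alph*)]
\item Factor $f^M$. By Theorem~\ref{bertini}, this gives $r$, the multiplicities $e_i$, and each $g_i^M$ up to a unit. Fix one factor $g=g_i$.

Let $M_j$ be $M$ with the $j$-th standard basis vector appended as a row, and call the new variable $Z$. This matrix is again faithful. Factoring $f^{M_j}$ gives $g^{M_j}$ up to a unit; we recognize it among the factors by setting $Z=1$. By part a) of Theorem~\ref{bertini}, the smallest exponent of $Z$ in $g^{M_j}$ is $0$ and the largest is the degree of $g$ in $X_j$. This determines that degree, and it determines $g^{M_j}$ up to a unit that does not involve $Z$.

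We record two more pieces of data for later use. Order $\Z^m$ lexicographically, and for $0\neq h\in R_n$ let $\init(h)$ be the sum of those terms $h_bX^b$ for which $Mb$ is largest. This operation is multiplicative. Since $\init(f)$ is a single term, so is $\init(g)$. Scale $g$ so that $\init(g)=X^b$. The leading term of $g^{M_j}$ with respect to $Y_1,\dots,Y_m$ is $Z^{b_j}Y^{Mb}$, so we can read off $b$. We now know $g^M$ exactly, as its leading term is $Y^{Mb}$.

Next, choose a standard basis vector $\lambda\in\Z^m$ transversal to $g^M$. By \eqref{commute}, $w=M^T\lambda$ is transversal to $g$. The polynomial
\[
u=f\,\frac{\delta_wg}{g}
\]
is supported on $K_F$, where $M$ is injective. We recover it from $u^M=f^M\delta_\lambda g^M/g^M$.

\item We work over $\F_{q'}$. First, let $x\in(\F_{q'}^\times)^n$, and write $h_x=h(x_1X_1,\dots,x_nX_n)$ for any polynomial $h$. As $g_x$ and $\delta_wg_x$ are relatively prime, $g_x$ is a product of nonassociated irreducible elements $g'$, and $w$ is transversal to each of them. They divide $f_x$, which is supported on $F$. By Theorem~\ref{bertini}, their images $(g')^M$ are irreducible and nonassociated.

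Moreover, $\lambda$ is transversal to each $(g')^M$. Indeed, $f_x$ and $f_x\delta_wg'/g'$ are linearly independent over $\F_p$, and so are their images by Lemma~\ref{lifting}. It follows that $g_x^M$ is, up to a unit, the denominator in lowest terms of
\[
\frac{\delta_\lambda g_x^M}{g_x^M}=\frac{u_x^M}{f_x^M}.
\]
We find this denominator by factoring $u_x^M$ and $f_x^M$. The unit is determined by the leading term of $g_x^M$, which is $x^bY^{Mb}$. Finally, $g(x)=g_x^M(1,\dots,1)$.

If $x$ has a zero coordinate, we interpolate the polynomial $g(x_1+t,\dots,x_n+t)$ from $nd+1$ values of $t$ at which all its arguments are nonzero. Here and in c), if the field has too few elements for interpolation, we pass to a large enough extension, which can be found by exhaustive search.

\item We use the substitution of Klivans and Spielman \cite{KS01}. For $T=2,4,8,\dots$, choose a prime $\ell$ with $ndT^2<\ell\leq2ndT^2$. For each $t\in\F_\ell$, let $v_j\in\{0,\dots,\ell-1\}$ represent $t^{j-1}$. Using b), interpolate the $n$ bivariate polynomials
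\[
g(Z^{v_1},\dots,Z^{v_{j-1}},WZ^{v_j},Z^{v_{j+1}},\dots,Z^{v_n}),\qquad j=1,\dots,n.
\]
Suppose that $\langle v,\cdot\rangle$ is injective on $\supp(g)$. Then, the same powers of $Z$ occur in all these polynomials, each in a single term. That term shows the coefficient of the corresponding term of $g$, and its power of $W$ shows the exponent of $X_j$. We can thus read off $g$.

Once $T\geq|\supp(g)|$, this happens for some $t$. Indeed, each pair of points of $\supp(g)$ excludes only the roots of a nonzero polynomial of degree less than $n$ over $\F_\ell$.

It remains to recognize a correct answer. Whenever the $n$ polynomials are nonzero and have the shape just described, we read off a candidate $\tilde g\neq0$, taking its coefficients from the first of them. Its degree in each variable is at most that of $g$. We accept it if
\[
f\,\delta_w\tilde g=u\,\tilde g.
\]
The polynomial $g$ passes this check. Conversely, if $\tilde g$ passes, then $\delta_w\tilde g/\tilde g$ has a pole along $g$, so $g$ divides $\tilde g$. By the degree bounds, $\tilde g$ is a scalar multiple of $g$, and the coefficient of $X^b$ gives the scalar.

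The procedure stops with $T\leq2|\supp(g)|$, after $\poly(n,d,T)$ evaluations and checks.
\qedhere
\end{enumerate}
\end{proof}

Two natural problems are not resolved by these arguments. First, $p$ enters the exponent of the running time through the size of $(p-1)F$, so the method gives nothing useful in large characteristic.

\begin{question}
Can the exponents in Theorems~\ref{irreducibility} and~\ref{factoring} be made independent of $p$?
\end{question}

Second, we have bounded the number of terms of $f\delta_wg/g$, but not that of the factor $g$ itself. Von zur Gathen and Kaltofen \cite{GK85} asked how large the latter can be. (See \cite{BSV20} and \cite{BHS26} for the known bounds.) The bound in Lemma~\ref{size} suggests the following.

\begin{question}
For fixed $p$, does every factor of $f$ have at most $s^{O(\log d)}$ terms?
\end{question}

\begin{thebibliography}{BKRSS25}

\bibitem[BHS26]{BHS26}
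V.~Bhargava, I.~Hu, and A.~Shaaban, \emph{On sparsity gaps in symmetric polynomial factors}, arXiv:2612.07697, 2026.

\bibitem[BKRS26]{BKRS26}
S.~Bhattacharjee, R.~Kothary, S.~S.~Rai, and S.~Saraf, \emph{Deterministic algorithms for low individual degree factors of sparse polynomials}, arXiv:2606.27293, 2026.

\bibitem[BKRSS25]{BKRSS25}
S.~Bhattacharjee, M.~Kumar, V.~Ramanathan, R.~Saptharishi, and S.~Saraf, \emph{Deterministic factorization of constant-depth algebraic circuits in subexponential time}, Proceedings of FOCS 2025.

\bibitem[BSV20]{BSV20}
V.~Bhargava, S.~Saraf, and I.~Volkovich, \emph{Deterministic factorization of sparse polynomials with bounded individual degree}, J. ACM \textbf{67} (2020), article 8.

\bibitem[BV25]{BV25}
P.~Bisht and I.~Volkovich, \emph{On solving sparse polynomial factorization related problems}, Comput. Complexity \textbf{34} (2025), article 7.

\bibitem[Chr79]{Chr79}
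G.~Christol, \emph{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. \textbf{9} (1979), 141--145.

\bibitem[CS26]{CS26}
A.~Chuyoon and A.~Shpilka, \emph{On factorization of sparse polynomials of bounded individual degree}, arXiv:2603.07589, 2026.

\bibitem[DST24]{DST24}
P.~Dutta, A.~Sinhababu, and T.~Thierauf, \emph{Derandomizing multivariate polynomial factoring for low degree factors}, Proceedings of APPROX/RANDOM 2024.

\bibitem[FMZ18]{FMZ18}
C.~Fuchs, V.~Mantova, and U.~Zannier, \emph{On fewnomials, integral points, and a toric version of Bertini's theorem}, J. Amer. Math. Soc. \textbf{31} (2018), 107--134.

\bibitem[Gao03]{Gao03}
S.~Gao, \emph{Factoring multivariate polynomials via partial differential equations}, Math. Comp. \textbf{72} (2003), 801--822.

\bibitem[GHM+21]{GHM+21}
F.~Gandini, M.~Hering, D.~Maclagan, F.~Mohammadi, J.~Rajchgot, A.~K.~Wheeler, and J.~Yu, \emph{Toric and tropical Bertini theorems in positive characteristic}, preprint, 2021.

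\bibitem[GK85]{GK85}
J.~von zur Gathen and E.~Kaltofen, \emph{Factoring sparse multivariate polynomials}, J. Comput. System Sci. \textbf{31} (1985), 265--287.

\bibitem[Jac37]{Jac37}
N.~Jacobson, \emph{Abstract derivation and Lie algebras}, Trans. Amer. Math. Soc. \textbf{42} (1937), 206--224.

\bibitem[Kal89]{Kal89}
E.~Kaltofen, \emph{Factorization of polynomials given by straight-line programs}, Adv. Comput. Res. \textbf{5} (1989), 375--412.

\bibitem[KS01]{KS01}
A.~Klivans and D.~Spielman, \emph{Randomness efficient identity testing of multivariate polynomials}, Proceedings of STOC 2001, 216--223.

\bibitem[KT90]{KT90}
E.~Kaltofen and B.~M.~Trager, \emph{Computing with polynomials given by black boxes for their evaluations: greatest common divisors, factorization, separation of numerators and denominators}, J. Symbolic Comput. \textbf{9} (1990), 301--320.

\bibitem[Len85]{Len85}
A.~K.~Lenstra, \emph{Factoring multivariate polynomials over finite fields}, J. Comput. System Sci. \textbf{30} (1985), 235--248.

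\bibitem[Nie93]{Nie93}
H.~Niederreiter, \emph{A new efficient factorization algorithm for polynomials over small finite fields}, Appl. Algebra Engrg. Comm. Comput. \textbf{4} (1993), 81--87.

\bibitem[Nis92]{Nis92}
N.~Nisan, \emph{Pseudorandom generators for space-bounded computation}, Combinatorica \textbf{12} (1992), 449--461.

\end{thebibliography}

\end{document}
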